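# Stolz's conjecture for almost spin manifolds and twisted Conner–Floyd isomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Stolz's 1995 conjecture: a closed manifold of dimension at least five with spin universal cover admits positive scalar curvature if its fundamental class vanishes in the twisted connective real K-homology of its fundamental group. We also show that twisted Spin and Spin$^c$ bordism determine twisted real and complex K-homology. Combining these results, we prove the stable Gromov–Lawson–Rosenberg conjecture for manifolds with spin universal cover, orientable or not, whenever the relevant Baum–Connes assembly map is injective.

## 1. Introduction

Khorami's universal coefficient theorem for twisted K-theory [Kh] grew out of the question whether twisted bordism determines twisted K-homology. The real version of this question governs the existence of metrics of positive scalar curvature (psc).

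A closed connected manifold $M^n$ is *almost spin* if its universal cover is spin. Put $\pi=\pi_1M$ and
$$K=\tau_{\le2}BO\simeq K(\mathbb Z/2,1)\times K(\mathbb Z/2,2).$$
The first two normal Stiefel–Whitney classes of $M$ come from a *twist* $u:B\pi\to K$. The manifold defines a class $[M]$ in the twisted spin bordism group $\Omega_n(B\pi;u)$, and the Atiyah–Bott–Shapiro orientation gives maps
$$\Omega_n(B\pi;u)\xrightarrow{\ \alpha\ }ko_n(B\pi;u)\longrightarrow KO_n(B\pi;u).$$
Fix a simply connected spin 8-manifold $\mathrm{Bt}$ with $\hat A=1$. We call $M$ *stably psc* if $M\times \mathrm{Bt}^k$ admits psc for some $k$.

### Previous results

For the trivial twist, the following are known.

* Spin and Spin$^c$ bordism determine real and complex K-homology (Hopkins–Hovey [HH]).
* A spin manifold of dimension $n\geq5$ with $\alpha[M]=0$ admits psc. This is due to Stolz [St2] at the prime 2, and to Jung and Führing [F] away from 2.
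* A spin manifold is stably psc exactly when its Dirac index in $KO_n(C_r^*\pi)$ vanishes, provided $\pi$ is finite (Rosenberg–Stolz [RS]) or, more generally, has injective Baum–Connes assembly map (Stolz; see [St3]). The unstable statement is false in general [Sc1].

In 1995 Stolz conjectured that the second statement holds for all almost spin manifolds; see the introductions of [HJ] and [HS]. Twists induced by vector bundles can be treated by applying the untwisted theory to a Thom spectrum, but general twists are not of this form.

Hebestreit and Joachim [HJ] proved a twisted Anderson–Brown–Peterson splitting as a step towards the conjecture. They found that parts of Stolz's argument do not carry over, and left the conjecture open. Twisted versions of the Hopkins–Hovey theorem are announced as forthcoming work in [Kh] for Spin$^c$ and in [HJ] for Spin. I know of no published proof of either.

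### New results

**Theorem A.** *Let $X$ be a space and $\zeta:X\to K$ any twist.*

1. *After localization at 2, the sequence*
$$\Omega_{n-8}(B\mathrm{PSp}(3)\times X;\zeta)\xrightarrow{\ T\ }\Omega_n(X;\zeta)\xrightarrow{\ \alpha\ }ko_n(X;\zeta)\to0$$
*is exact. Here $T$ takes a manifold to the total space of the associated $\mathbb{HP}^2$-bundle.*
2. *For $n\ge5$, every class in the integral kernel of $\alpha$ is represented by a psc manifold.*
3. *(Stolz's conjecture.) An almost spin manifold $M$ of dimension $n\ge5$ with $\alpha[M]=0$ in $ko_n(B\pi;u)$ admits psc. More generally, $M$ admits psc if and only if $\alpha[M]$ is the class of some psc twisted spin manifold over $(B\pi,u)$.*

**Theorem B.** *For all twists $\zeta:X\to K$ and $\tau:X\to K(\mathbb Z,3)$, the Atiyah–Bott–Shapiro orientations induce isomorphisms*
$$\Omega_*(X;\zeta)\otimes_{\Omega_*^{\rm Spin}}KO_*\cong KO_*(X;\zeta),\qquad \Omega_*^{{\rm Spin}^c}(X;\tau)\otimes_{\Omega_*^{{\rm Spin}^c}}KU_*\cong KU_*(X;\tau).$$
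*The same holds for pairs of spaces.*

The Dirac operator on the universal cover of an almost spin manifold defines a class $D(M)$ in the twisted equivariant $KO$-homology of $\underline E\pi$, the classifying space for proper actions. Baum–Connes assembly takes $D(M)$ to the twisted index $\operatorname{ind}(M)$, which obstructs psc. The definitions are recalled in §6.1.

**Theorem C.** *Let $M^n$ be almost spin, with fundamental group $\pi$.*

1. *If $D(M)=0$, then $M$ is stably psc. No hypothesis on $\pi$ is needed.*
2. *Suppose that the assembly map (6.2) is injective. Then $M$ is stably psc if and only if $\operatorname{ind}(M)=0$. This applies to all a-T-menable groups, including finite and amenable groups, and to all hyperbolic groups.*
3. *If in addition $n\ge5$ and $\pi$ has cohomological dimension at most $n+4$, then $M$ itself admits psc if and only if $\operatorname{ind}(M)=0$.*

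A manifold that is not almost spin is always stably psc, because $\mathrm{Bt}$ is oriented bordant to a psc manifold (see the end of [RS]). Thus, for the groups named in (2), the stable existence problem is settled for all closed manifolds.

### The main idea

We do not try to twist Stolz's Adams spectral sequence argument. At the prime 2 we write $M\mathrm{Spin}\simeq Y\wedge ko$, where $Y$ is a wedge of finite spectra that detects all the Steenrod module generators of $H^*M\mathrm{Spin}$. Multiplying $Y\to M\mathrm{Spin}$ by *any* section of $\alpha$ then gives an equivalence. The section need not be multiplicative, even in homology, so we may use the twisted section supplied by [HJ]. The twisted kernel of $\alpha$ is consequently generated by untwisted classes, to which the untwisted theorems apply.

Related bottom-cell arguments, without twists, occur in [HH] and in the corrected version of [BR].

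## 2. Conventions and quoted results

Write $\mathbf M=M\mathrm{Spin}$ and $\Omega_*=\pi_*\mathbf M$, and let $\beta=[\mathrm{Bt}]\in\Omega_8$. The orientation $\alpha:\mathbf M\to ko$ is a map of $E_\infty$-rings [J].

The truncation $w:BO\to K$ is an infinite loop map with fibre $B\mathrm{Spin}$. The Thom spectra of its fibres form a local system $\mathbf M_K$ of $\mathbf M$-modules on $K$, with fibre $\mathbf M$ at the base point. For an $\mathbf M$-module $R$, put
$$R_K=R\wedge_{\mathbf M}\mathbf M_K,\qquad R_*(X;\zeta)=\pi_*\operatorname*{hocolim}_X\zeta^*R_K .$$
For $R=\mathbf M$ this is $\Omega_*(X;\zeta)$. Its cycles are closed manifolds $W$ with a map $f:W\to X$ and a homotopy $\zeta f\simeq w\nu_W$, where $\nu_W$ is the stable normal bundle. For K-theory, these definitions agree with the operator-algebraic ones by [HJ, Appendix C] and [HS].

The classes with a psc representative form a subgroup of $\Omega_n(X;\zeta)$.

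Let $G=\mathrm{PSp}(3)$. The vertical tangent bundle of the universal $\mathbb{HP}^2$-bundle over $BG$ is spin. The fibrewise Pontryagin–Thom construction therefore gives a map $t:\Sigma^8BG_+\to\mathbf M$. Let $T:\Sigma^8BG_+\wedge\mathbf M\to\mathbf M$ be its $\mathbf M$-linear extension.

We use the following results.

**(Q1)** [ABP] At the prime 2, $\mathbf M\simeq\bigvee_{i\ge0}R_i$, where $R_0=ko$ and $\alpha$ is the projection onto $R_0$. Each $R_i$ is a suspension of $ko$, of its 1-connected cover $ko\langle2\rangle$, or of $H\mathbb F_2$. The connectivities tend to infinity.

**(Q2)** [HJ, §5] At the prime 2, the splitting in (Q1) extends to a splitting of local systems on $K$. In particular, $\alpha:\mathbf M_K\to ko_K$ has a 2-local section $s$, as a map of local systems of spectra.

**(Q3)** [St1, St2] At the prime 2, $T$ lifts to a split surjection of spectra onto the homotopy fibre of $\alpha:\mathbf M\to ko$.

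**(Q4)** [St2, F] A closed connected spin manifold $W$ of dimension $n\geq5$ whose class vanishes in $ko_n(B\pi_1W)$ admits psc.

**(Q5)** [HH] For every spectrum $Z$, the map $\mathbf M_*(Z)\otimes_{\Omega_*}KO_*\to KO_*(Z)$ is an isomorphism.

**(Q6)** (The Gromov–Lawson bordism theorem; see [HJ, §2.1 and Appendix B].) An almost spin manifold $M$ of dimension $n\geq5$ admits psc if $[M]\in\Omega_n(B\pi;u)$ has a psc representative.

## 3. The kernel of the twisted orientation

### 3.1. At the prime 2

In this subsection all spectra are 2-local and cohomology has coefficients in $\mathbb F_2$. Let $\mathcal A$ be the Steenrod algebra, and let $\mathcal A(1)$ be the subalgebra generated by $Sq^1$ and $Sq^2$. By [Sg1],
$$H^*ko=\mathcal A\otimes_{\mathcal A(1)}\mathbb F_2,\qquad H^*ko\langle2\rangle=\Sigma^2\mathcal A/\mathcal ASq^3.$$
For a finite spectrum $Y$, the first formula gives
$$H^*(Y\wedge ko)\cong\mathcal A\otimes_{\mathcal A(1)}H^*Y.\tag{3.1}$$

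**Lemma 3.1.** *Each $R_i$ is equivalent to $Y_i\wedge ko$ for a finite spectrum $Y_i$ whose cohomology is a cyclic $\mathcal A(1)$-module.*

*Proof.* For $ko$, take the sphere. For $H\mathbb F_2$, take a finite spectrum whose cohomology is free of rank one over $\mathcal A(1)$ [DM], and use (3.1).

Let $R=\Sigma^{-2}ko\langle2\rangle$, with bottom class $x$. Through degree four, $H^*R$ has the basis
$$x,\quad Sq^1x,\quad Sq^2x,\quad Sq^2Sq^1x,\quad Sq^2Sq^2x,\quad Sq^4x.$$
Choose a minimal cell structure on $R$. Let $J$ consist of the 3-skeleton and one 4-cell on which $Sq^2Sq^2x$ is nonzero. Then $H^*J$ is the five-dimensional module $\mathcal A(1)/\mathcal A(1)Sq^3$.

Since $R$ is a $ko$-module, the inclusion of $J$ extends to a map $J\wedge ko\to R$. By (3.1), both sides have cohomology $\mathcal A/\mathcal ASq^3$. The map preserves the generator, so it is an equivalence. ∎

Put $Y=\bigvee_iY_i$, with $Y_0=S^0$. Let $\iota:Y\to Y\wedge ko$ be induced by the unit of $ko$.

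**Lemma 3.2.** *Every self-map $\phi$ of the spectrum $Y\wedge ko$ with $\phi\iota\simeq\iota$ is an equivalence.*

*Proof.* Both $H^*(Y_i\wedge ko)$ and $H^*Y_i$ are cyclic $\mathcal A$-modules, and $\iota^*$ takes the generator of the first to the generator of the second. Hence $\iota^*$ induces an isomorphism
$$\mathbb F_2\otimes_{\mathcal A}H^*(Y\wedge ko)\cong\mathbb F_2\otimes_{\mathcal A}H^*Y.$$
Since $\iota^*\phi^*=\iota^*$, the map $\phi^*$ induces the identity on the left side. By the graded Nakayama lemma, $\phi^*$ is surjective. The spectrum $Y\wedge ko$ is bounded below and of finite type. Thus $\phi^*$ is bijective and $\phi$ is an equivalence. ∎

By (Q1) and Lemma 3.1, there is an equivalence $\Psi:Y\wedge ko\to\mathbf M$ such that $\alpha\Psi$ is the projection onto $Y_0\wedge ko=ko$. Put $y=\Psi\iota$, with components $y_i:Y_i\to\mathbf M$. Then $\alpha y_0$ is the unit, and
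$$\alpha y_i\simeq0\qquad(i>0).\tag{3.2}$$

**Theorem 3.3.** *For any section $s$ as in (Q2), the composite*
$$\Phi:\ Y\wedge ko_K\xrightarrow{\ y\wedge s\ }\mathbf M\wedge\mathbf M_K\longrightarrow\mathbf M_K$$
*is an equivalence of local systems on $K$. Moreover, $\alpha\Phi$ is the projection onto $Y_0\wedge ko_K$.*

*Proof.* Since $K$ is connected, it suffices to check that $\Phi$ is an equivalence at the base point. There $s$ restricts to a section $s_0:ko\to\mathbf M$ of $\alpha$. This section preserves the unit, because $\pi_0\alpha$ is an isomorphism. The fibre $\Phi_0$ of $\Phi$ therefore satisfies
$$\Phi_0\iota\simeq y=\Psi\iota.$$
By Lemma 3.2, $\Psi^{-1}\Phi_0$ is an equivalence.

The composite $\alpha\Phi$ is $(\alpha y)\wedge(\alpha s)$ followed by the action $ko\wedge ko_K\to ko_K$. The last assertion follows from (3.2) and $\alpha s\simeq\mathrm{id}$. ∎

Given $(X,\zeta)$, let $N=\operatorname{hocolim}_X\zeta^*\mathbf M_K$, so that $\pi_*N=\Omega_*(X;\zeta)_{(2)}$. For a pair of spaces, let $N$ be the corresponding cofibre. The action of $\mathbf M$ on $N$ gives pairings
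$$[Y_i,\mathbf M]_*\otimes\pi_*(Y_i\wedge N)\to\pi_*N,\qquad f\otimes z\mapsto f\cdot z,$$
which are $\Omega_*$-linear in $f$.

**Corollary 3.4.** *The map $\alpha:\pi_*N\to ko_*(X;\zeta)_{(2)}$ is surjective. Every element of its kernel is a finite sum*
$$\sum_{i>0}y_i\cdot z_i,\qquad z_i\in\pi_*(Y_i\wedge N).$$

*Proof.* Pull Theorem 3.3 back to $X$ and take homotopy colimits. The map $\alpha$ becomes the projection onto the summand $i=0$. On the $i$-th summand, $\Phi$ factors through the map $Y_i\wedge N\to N$ defined by $y_i$. ∎

### 3.2. Away from 2

Let $P$ be the homotopy fibre of $\zeta:X\to K$. The twist is trivialized on $P$.

**Lemma 3.5.** *For every $\mathbf M$-module $R$, the map $P\to X$ induces an isomorphism from the coinvariants of $\pi_1K=\mathbb Z/2$:*
$$\big(R_*(P)[\tfrac12]\big)_{\mathbb Z/2}\cong R_*(X;\zeta)[\tfrac12].$$
*The action and the isomorphism are $\Omega_*$-linear and natural in $R$. The same holds for pairs.*

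*Proof.* Computing the homotopy colimit over $X$ first along the fibres of $\zeta$ gives a spectral sequence with local coefficients
$$H_a\big(K;R_b(P)[\tfrac12]\big)\Longrightarrow R_{a+b}(X;\zeta)[\tfrac12].$$
The universal cover $K(\mathbb Z/2,2)$ of $K$ is $\mathbb Z[\frac12]$-acyclic, and $\pi_1K$ has order two. So only the column $a=0$ is nonzero. ∎

Taking these coinvariants is exact, since 2 is inverted.

## 4. Proof of Theorem A

**(1)** Work 2-locally. The geometric transfer is induced by
$$T_N:\ \Sigma^8BG_+\wedge N\xrightarrow{\ t\wedge1\ }\mathbf M\wedge N\to N.$$
Indeed, the Pontryagin–Thom collapse for the total space of a bundle is the collapse for its base followed by the fibrewise collapse. The normal structure of the total space is the sum of the twisted spin structure of the base and the spin structure along the fibres.

By (Q3), $\alpha t\simeq0$, so $\alpha T_N\simeq0$. By (Q3) and (3.2), each $y_i$ with $i>0$ lifts along $T$ to a map
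$$\tilde y_i:Y_i\to\Sigma^8BG_+\wedge\mathbf M.$$
By associativity of the action, the map $Y_i\wedge N\to N$ defined by $y_i$ is the composite
$$Y_i\wedge N\xrightarrow{\tilde y_i\wedge1}\Sigma^8BG_+\wedge\mathbf M\wedge N\longrightarrow\Sigma^8BG_+\wedge N\xrightarrow{T_N}N.$$
Corollary 3.4 now gives exactness.

**(2)** Let $x\in\Omega_n(X;\zeta)$ satisfy $\alpha(x)=0$. By (1), an odd multiple of $x$ is represented by an $\mathbb{HP}^2$-bundle with structure group $G$. Since $G$ acts on $\mathbb{HP}^2$ by isometries, shrinking the fibres gives a psc metric on the total space.

By Lemma 3.5 and exactness of coinvariants, some $2^kx$ is the image of a class $x'\in\Omega_n^{\rm Spin}(P)$ with $\alpha(x')=0$ in $ko_n(P)$. Both $x'$ and this relation are defined over a finite complex $P'$ mapping to $P$. Treating components separately, we may assume that $P'$ is connected.

By surgery in dimensions zero and one, represent the class by a connected spin manifold $W\to P'$ that induces an isomorphism on fundamental groups. Its class in $ko_n(B\pi_1W)$ vanishes, so $W$ admits psc by (Q4).

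The subgroup of psc classes thus contains both $2^kx$ and an odd multiple of $x$. Hence it contains $x$.

**(3)** Suppose that $\alpha[M]=\alpha[W]$, where $W$ has psc or is empty. By (2), $[M]-[W]$ is a psc class, and therefore so is $[M]$. Apply (Q6). The converse is immediate. ∎

## 5. Proof of Theorem B

The arguments apply without change to pairs.

### The real case

The map $\Omega_*\to ko_*$ is onto. If $\mathfrak a$ denotes its kernel, then
$$KO_*=(\Omega_*/\mathfrak a)[\beta^{-1}],\qquad KO_*(X;\zeta)=ko_*(X;\zeta)[\beta^{-1}].$$
It suffices to prove the theorem after inverting 2 and after localizing at 2.

After inverting 2, apply (Q5) to $P$ and take $\mathbb Z/2$-coinvariants. Coinvariants commute with tensor products, so Lemma 3.5 gives the result.

Now localize at 2. Surjectivity follows from Corollary 3.4. For injectivity, let $x\in\pi_*N$ map to zero in $KO_*(X;\zeta)_{(2)}$. We must show that $\beta^mx\in\mathfrak a\,\pi_*N$ for some $m$.

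Some $\beta^kx$ maps to zero in connective K-homology. By Corollary 3.4, it is a finite sum
$$\beta^kx=\sum_{i>0}y_i\cdot z_i.$$
Regard $y_i$ as an element of $\mathbf M_0(DY_i)$, where $DY_i$ is the Spanier–Whitehead dual. Its image in $KO_0(DY_i)$ vanishes by (3.2). By (Q5), there is an $l$ such that, for each of the finitely many $i$ that occur,
$$\beta^ly_i=\sum_ja_{ij}f_{ij}\qquad\text{with } a_{ij}\in\mathfrak a,\ f_{ij}\in[Y_i,\mathbf M]_*.$$
Therefore
$$\beta^{k+l}x=\sum_{i,j}a_{ij}(f_{ij}\cdot z_i)\in\mathfrak a\,\pi_*N.$$

### The complex case

Put $A=\Sigma^\infty_+\mathbb{CP}^\infty$. Let $Q$ be the $A$-module $\Sigma^\infty_+P_\tau$, where $P_\tau\to X$ is the principal $\mathbb{CP}^\infty$-bundle classified by $\tau$. There are $E_\infty$-maps $A\to M\mathrm{Spin}^c\to KU$, and [ABG]
$$\Omega_*^{{\rm Spin}^c}(X;\tau)=\pi_*(M\mathrm{Spin}^c\wedge_AQ),\qquad KU_*(X;\tau)=\pi_*(KU\wedge_AQ).$$

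Let $b\in\pi_2A$ be the reduced class of $\mathbb{CP}^1$. By Snaith's theorem [Sn], $A[b^{-1}]\to KU$ is an equivalence. Hence $R=M\mathrm{Spin}^c[b^{-1}]$ is a $KU$-algebra, and the orientation $R\to KU$ is an augmentation of this algebra.

We claim that $R_*$ is torsion-free. A Spin$^c$ bordism class is determined by its rational characteristic numbers and its Stiefel–Whitney numbers [Sg2, Chapter XI]. If $x$ is torsion, the rational numbers of $bx$ vanish. Its Stiefel–Whitney numbers also vanish, since $b$ maps to $\Omega_2^{SO}=0$. Thus $bx=0$, which proves the claim.

It follows that $R_*$ is flat over $KU_*=\mathbb Z[b^{\pm1}]$. Consequently
$$\Omega_*^{{\rm Spin}^c}(X;\tau)[b^{-1}]=\pi_*\big(R\wedge_{KU}(KU\wedge_AQ)\big)\cong R_*\otimes_{KU_*}KU_*(X;\tau).$$
Tensoring along the augmentation $R_*\to KU_*$ gives the theorem. ∎

## 6. The stable Gromov–Lawson–Rosenberg conjecture

We use Theorems A and B to reduce Theorem C to the known case of spin manifolds with finite cyclic fundamental group. Passing through proper actions is Stolz's strategy in the spin case [St3]. Step 3 below adapts Lück's equivariant Chern character [Lü].

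### 6.1. Set-up

Let $\pi$ be a countable group with a twist $u:B\pi\to K$. Let $L$ be the one-dimensional real representation given by $\pi\to\pi_1K=\{\pm1\}$. The difference $w(L)-u$ is trivial on fundamental groups, so we may fix a lift $v:B\pi\to K(\mathbb Z/2,2)$. It classifies a central extension
$$1\to\{1,c\}\to\hat\pi\to\pi\to1.$$
Write $\hat H\subset\hat\pi$ for the preimage of a subgroup $H\subset\pi$.

A *$u$-manifold* is a proper cocompact $\pi$-manifold $W$ with a $\hat\pi$-equivariant spin structure on $TW\oplus L$, on which $c$ acts as $-1\in\mathrm{Spin}$. For a free action, this is the same as a twisted spin structure on $W/\pi$ over $(B\pi,u)$.

Let $KO^\Gamma_*$ denote Kasparov's equivariant K-homology, with $\Gamma$-compact supports, on proper $\Gamma$-CW pairs [Ka]. We use its standard properties:

* It is a homology theory with external products, an action of equivariant vector bundles, and Thom isomorphisms for spin representations.
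* It has induction isomorphisms along homomorphisms whose kernel acts freely.
* Dirac classes of spin manifolds are compatible with boundaries, restriction to open subsets, products and induction.
* For finite $\Gamma$, it is represented by the genuine $\Gamma$-spectrum $KO_\Gamma$.

If $c$ acts trivially on a space, its $\hat\pi$-equivariant K-homology splits according to the sign by which $c$ acts on cycles. Denote the negative summand by a superscript $-$. For a proper $\pi$-CW complex $Z$, define
$$h_n(Z)=KO_{n+1}^{\hat\pi}\big(Z\times(DL,SL)\big)^-,$$
where $DL$ and $SL$ are the unit disc and sphere. Define relative groups in the same way. A $u$-manifold $W^n$ has a Dirac class $[W]\in h_n(W,\partial W)$, namely that of $W\times DL$.

Write $h^H_*$ for the same theory for a subgroup $H$. For finite subgroups, these theories are $RO(H)$-modules with restriction and induction maps. They satisfy Frobenius reciprocity and the double coset formula.

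For free $Z$, Dirac classes give a natural map
$$\Omega_*(Z/\pi;u)\otimes_{\Omega_*}KO_*\to h_*(Z).$$
By Theorem B, its source is a homology theory. The map is an isomorphism for the orbit $Z=\pi$, and hence for all free $Z$. Writing $E=E\pi$, we obtain an isomorphism that preserves the classes of manifolds:
$$KO_*(B\pi;u)\cong h_*(E).\tag{6.1}$$

For an almost spin manifold $M$, define $D(M)\in h_n(\underline E\pi)$ to be the image of $[\widetilde M]$.

By equivariant Bott periodicity, the factor $(DL,SL)$ can be replaced by coefficients in the Clifford algebra $\mathrm{Cl}(L)$. Since $\underline E\pi$ is also a model for $\underline E\hat\pi$, the real Baum–Connes assembly map for $\hat\pi$ with these coefficients restricts to a map
$$h_*(\underline E\pi)\longrightarrow KO_*\big(\mathrm{Cl}(L)\rtimes_r\hat\pi\big),\tag{6.2}$$
where we suppress a fixed degree shift. It sends $D(M)$ to the index $\operatorname{ind}(M)$ of the Clifford-linear Dirac operator on $\widetilde M$. By the Lichnerowicz formula and Bott periodicity, this index vanishes if $M$ is stably psc.

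Let $\mathrm{Pos}_n\subset h_n(E)$ be the subgroup of classes $\beta^{-k}[W]$, where $W$ is a free $u$-manifold of dimension $n+8k$, without boundary, that has an invariant psc metric.

**Proposition 6.1.** *The kernel of $h_n(E)\to h_n(\underline E\pi)$ is contained in $\mathrm{Pos}_n$.*

### 6.2. Proof of Proposition 6.1

It suffices to prove the containment after localizing at each prime. Fix a prime $p$, and localize all homology and cohomology groups at $p$.

Let $E_{\rm cyc}$ and $E_p$ be the classifying $\pi$-spaces for the families of finite cyclic subgroups and of cyclic $p$-subgroups. For a finite cyclic group, let $\lambda$ denote a faithful complex character, regarded as a real two-dimensional representation.

**Step 1. The map $h_*(E_p)\to h_*(\underline E\pi)$ is injective.**

For a finite group $\Gamma$, smashing with $KO_\Gamma$ inverts every $\Gamma$-map that is an equivalence on the fixed points of all cyclic subgroups [MNN, §5]. Taking $\Gamma=\hat H$ shows that $h_*^H(E_{\rm cyc})\cong h^H_*(\mathrm{pt})$ for every finite $H\subset\pi$. Induction over the cells of $\underline E\pi$ gives
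$$h_*(E_{\rm cyc})\cong h_*(\underline E\pi\times E_{\rm cyc})\cong h_*(\underline E\pi).$$
Since $E_{\rm cyc}\times E_p\simeq E_p$, it remains to show that $h_*(Z\times E_p)\to h_*(Z)$ is injective for each finite $\pi$-subcomplex $Z\subset E_{\rm cyc}$.

For a finite cyclic group $H$ with Sylow $p$-subgroup $H_p$, put
$$e_H=\frac{[\mathbb R[H/H_p]]}{[H:H_p]}\in RO(H)_{(p)}.$$
Its character is the indicator function of $H_p$. The $e_H$ are therefore idempotents, compatible with restriction and conjugation.

Equivariant vector bundles define a multiplicative cohomology theory $KO_\pi^*$ on finite proper complexes [LO]. We construct an idempotent $e\in KO^0_\pi(Z)$ that restricts to $e_H$ along every map $\pi/H\to Z$.

Such an element exists on the 0-skeleton. Suppose it has been constructed on the $k$-skeleton. Its pullback to an attaching sphere $\pi/H\times S^k$ is an idempotent that differs from the constant class $e_H$ by a nilpotent element. The two idempotents are therefore equal. By Mayer–Vietoris, $e$ extends to the $(k+1)$-skeleton. The kernel of restriction to the $k$-skeleton is nilpotent, so the extension can be chosen idempotent. This completes the construction.

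The element $e$ acts as the identity on $h_*(Z\times E_p)$, because $e_H=1$ for $p$-groups. We claim that
$$e\,h_*(Z\times E_p)\to e\,h_*(Z)$$
is an isomorphism. By induction over the cells of $Z$, it suffices to show that $e_H$ annihilates the relative group $h_*^H(\mathrm{pt},E_p)$. By Frobenius reciprocity, multiplication by $e_H$ factors through $h_*^{H_p}(\mathrm{pt},E_p)$. This group is zero, since $E_p$ is $H_p$-contractible. The claim and the injectivity follow.

**Step 2. The relative term is rational.**

Let $\bar E$ be the cone on $E$, and put $r_*(Z)=h_*(Z\times(\bar E,E))$. By Step 1, the kernel in Proposition 6.1 is the image of
$$\partial:r_{n+1}(E_p)\to h_n(E_p\times E)=h_n(E).\tag{6.3}$$

Let $C\subset\pi$ be a cyclic $p$-group. As a $C$-space, $\bar E/E$ is equivalent to the colimit of the representation spheres $S^{4k\lambda}$. The representation $4\lambda$ is spin and has dimension eight. The Thom isomorphism therefore gives
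$$r_*(\pi/C)=h^C_*(\bar E,E)\cong h_*^C(\mathrm{pt})[\chi^{-1}],$$
where $\chi\in RO(C)$ is the Euler class of $4\lambda$.

The class $\chi$ has virtual dimension zero. It is thus nilpotent in
$$RO(C)/p\ \subset\ R(C)/p=\mathbb F_p[x]/(x-1)^{|C|}.$$
Inverting $\chi$ consequently inverts $p$, and $r_*(\pi/C)$ is a rational vector space. By induction over cells, so is $r_*(Z)$ whenever all isotropy groups of $Z$ are cyclic $p$-groups.

**Step 3. Generators for $r_*(E_p)$.**

For a cyclic $p$-subgroup $C$, let $\theta_C\in RO(C)\otimes\mathbb Q$ be the idempotent whose character is the indicator function of the generators of $C$. Put
$$\Theta_C=\theta_C\,r_*(\pi/C).$$
Let $\Gamma_C\subset\hat\pi$ consist of the elements that centralize $\hat C$ and act trivially on $L$. Its image in $\pi$ is a normal subgroup of finite index in the normalizer $N_C$ of $C$. The group $N_C$ acts on $\Theta_C$ through automorphisms of $\pi/C$, and the image of $\Gamma_C$ acts trivially.

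Let $Z$ be a $\pi$-CW complex whose isotropy groups are cyclic $p$-groups. We define a pairing
$$\mu_C:\ \Omega_*^{\rm fr}(E\Gamma_C\times_{\Gamma_C}Z^C)\otimes\Theta_C\to r_*(Z).$$
A framed cycle $F$ determines a principal $\Gamma_C$-covering $\widetilde F$ and an equivariant map $\widetilde F\to Z^C$. For $a\in\Theta_C\subset h^C_*(\bar E,E)$, form the external product $[\widetilde F]\times a$. It is equivariant for $\Delta=\Gamma_C\times\hat C$.

Multiplication $\Delta\to\hat\pi$ is a homomorphism compatible with the actions on $L$, and its kernel acts freely on $\widetilde F$. Induction therefore gives a class in
$$h_*\big(\hat\pi\times_\Delta(\widetilde F\times(\bar E,E))\big).$$
This pair maps to $Z$ by way of $\widetilde F\to Z^C$. It also maps to $(\bar E,E)$, uniquely up to equivariant homotopy, because its subspace is $\pi$-free. Define $\mu_C(F\otimes a)$ to be the resulting image in $r_*(Z)$.

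The same construction for framed manifolds with boundary makes $\mu_C$ a transformation of homology theories in $Z$. As $\Theta_C$ is rational, its source is $H_*(Z^C/\Gamma_C;\mathbb Q)\otimes\Theta_C$. The group $N_C$ acts on this through a finite quotient. Restricting to invariants and summing over conjugacy classes gives a transformation of homology theories
$$\bigoplus_{(C)}\big(H_*(Z^C/\Gamma_C;\mathbb Q)\otimes\Theta_C\big)^{N_C}\longrightarrow r_*(Z).\tag{6.4}$$

We claim that (6.4) is an isomorphism. It suffices to take $Z=\pi/H$ with $H$ a cyclic $p$-group. Since $H$ has at most one subgroup of each order, the conjugacy classes that contribute correspond to the subgroups $C\subset H$, and $Z^C=N_C/H$. For a point $z\in Z^C$, viewed as a map $\pi/C\to Z$, we have $\mu_C(z\otimes a)=z_*a$. After identifying invariants with coinvariants, (6.4) is therefore the induction map
$$\bigoplus_{C\subset H}(\Theta_C)_{H/C}\to r_*(\pi/H).$$

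Let $\theta_C^H\in RO(H)\otimes\mathbb Q$ be the indicator function of the generators of $C$. These are orthogonal idempotents with sum 1, and $\theta^H_C$ restricts to $\theta_C$. Induction and restriction thus give maps between $\Theta_C$ and $\theta_C^Hr_*(\pi/H)$. On the first group, $\mathrm{res}\circ\mathrm{ind}$ is the norm of the $H/C$-action. On the second, $\mathrm{ind}\circ\mathrm{res}$ is multiplication by $[H:C]$. Hence induction gives an isomorphism
$$(\Theta_C)_{H/C}\cong\theta_C^Hr_*(\pi/H),$$
which proves the claim.

In particular, $r_*(E_p)$ is generated by the classes $\mu_C(F\otimes a)$. The trivial subgroup contributes nothing, since $r_*(\pi)=0$.

**Step 4. The generators have psc boundary.**

Fix a cyclic $p$-subgroup $C\ne1$. We first construct a representation $V$ with $V^C=0$ and a closed $u$-manifold $U$ for the group $C$ with the following property:

> The fixed set $U^C$ consists of $m>0$ points, each with a neighbourhood isomorphic to $V$ as a $u$-manifold.

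Put $V'=0$ if $L|_C$ is trivial, and $V'=L$ otherwise. Then $V'\oplus L$ is orientable. The group $H^2(C;\mathbb Z/2)$ is generated by $w_2(\lambda)$. Hence one of $V=V'$ and $V=V'\oplus\lambda$ satisfies $w_2(V\oplus L)=v|_C$. This $V$ has a $u$-structure, which we fix.

Call a $C$-manifold $U$ *$V$-spin* if the virtual bundle $TU-V$ is given an equivariant spin structure. Such a manifold inherits a $u$-structure from $V$. The product of a $V_1$-spin manifold and a $V_2$-spin manifold is $(V_1\oplus V_2)$-spin. It therefore suffices to construct $V$-spin manifolds with the required fixed points in three cases.

* For $V=0$, take a point.
* For $V=L$ nontrivial, take the circle $L/\mathbb Z$ with its translation-invariant trivialization $TU=U\times L$. Translation by $\frac12$ identifies neighbourhoods of its two fixed points.
* For $V=\lambda$, the circle $S(\lambda)$ is a free $\lambda$-spin manifold. The bordism group of such 1-manifolds is a twisted spin bordism group of $BC$ in degree one, and is finite. So finitely many copies of $D(\lambda)$ can be closed up by a free $\lambda$-spin surface.

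This gives $U$.

Now consider the $C$-homology theory $g_*=\theta_C(h_*^C\otimes\mathbb Q)$. It vanishes on every orbit other than $C/C$, so it depends only on $C$-fixed points. Thus
$$\Theta_C=g_*(\bar E,E)\cong g_*(\mathrm{pt})\cong g_*(DV,SV).$$
Let
$$\Theta^0_C=\theta_CKO^C_*(\bar E,E)\cong\theta_C\big(KO_*^C(\mathrm{pt})\otimes\mathbb Q\big)$$
be the untwisted analogue of $\Theta_C$. By the Thom isomorphism for $V\oplus L$, the group $g_*(DV,SV)$ is free over $\Theta_C^0$ on the class $[DV]$. Let $\epsilon\in g_*(\mathrm{pt})$ be the corresponding generator.

The maps
$$g_*(U^C)\longrightarrow g_*(U)\longrightarrow\bigoplus_{U^C}g_*(DV,SV)$$
are isomorphisms, and the second sends $[U]$ to $([DV],\dots,[DV])$. Hence the image of $[U]$ in $g_*(\mathrm{pt})$ is $m\epsilon$. Since $m\ne0$, every $a\in\Theta_C$ has the form
$$a=[U]\cdot a^0,\qquad a^0\in\Theta^0_C.$$

The boundary $\partial a^0$ lies in the kernel of the untwisted index map $KO_*(BC)\to KO_*(\mathbb RC)$. Up to Bott periodicity, this kernel is generated by psc spin manifolds over $BC$, by [RS, Theorem 4.6]; for cyclic groups, [BGS] proves even the unstable conjecture. Therefore
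$$\partial a^0=q\,\beta^{-k}[W],$$
where $q\in\mathbb Z_{(p)}$ and $W$ is a closed free spin $C$-manifold with an invariant psc metric. Compatibility of Dirac classes with products and induction now gives
$$\partial\mu_C(F\otimes a)=\pm q\,\beta^{-k}\big[\hat\pi\times_\Delta(\widetilde F\times U\times W)\big].$$

The manifold on the right is a free $u$-manifold, with quotient $F\times\big((U\times W)/C\big)$. It admits psc: choose an invariant product metric and shrink $W$.

By Step 3, the image of (6.3) is contained in $(\mathrm{Pos}_n)_{(p)}$. This proves Proposition 6.1. ∎

### 6.3. Proof of Theorem C

**(1)** Suppose that $D(M)=0$. By Proposition 6.1 and (6.1), there are $k\ge0$ and a psc twisted spin manifold $W$ over $(B\pi,u)$ such that
$$x=\beta^k[M]-[W]$$
maps to zero in $KO_*(B\pi;u)$. For some $l\ge1$, the class $\beta^lx$ then maps to zero in $ko_*(B\pi;u)$. By Theorem A(2), $\beta^lx$ is a psc class. So is $\beta^l[W]$, and hence so is $[M\times\mathrm{Bt}^{k+l}]$. By (Q6), $M\times\mathrm{Bt}^{k+l}$ admits psc.

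**(2)** If (6.2) is injective, then $\operatorname{ind}(M)=0$ implies $D(M)=0$, and (1) applies. The converse was noted in §6.1.

If $\pi$ is a-T-menable or hyperbolic, so is $\hat\pi$. These groups satisfy the Baum–Connes conjecture with coefficients [HK, La], and the real version follows from the complex one [Sc2]. The grading of $\mathrm{Cl}(L)$ causes no difficulty: up to a degree shift, it is equivariantly KK-equivalent to $C_0(L^{\oplus j})$ for a suitable $j$. Thus (6.2) is injective for these groups.

**(3)** The group $\pi$ is now torsion-free, so $\underline E\pi\simeq E$. If $\operatorname{ind}(M)=0$, then $\alpha[M]$ maps to zero in $KO_n(B\pi;u)$, by injectivity of (6.2) and by (6.1).

The cofibre of $ko\to KO$ has homotopy only in degrees at most $-4$. Since $\pi$ has cohomological dimension at most $n+4$, the twisted Atiyah–Hirzebruch spectral sequence gives $(KO/ko)_{n+1}(B\pi;u)=0$. Thus $ko_n(B\pi;u)\to KO_n(B\pi;u)$ is injective, and $\alpha[M]=0$. By Theorem A(3), $M$ admits psc. The converse is again the Lichnerowicz formula. ∎
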